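\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\DeclareMathOperator{\sign}{sign}

\begin{document}

\title{A short proof of the Hilbert--Smith conjecture for three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We give a short proof of Pardon's theorem that the $p$-adic integers $\Z_p$ cannot act faithfully on a connected three-manifold $M$. To a $\Z_p$-invariant map $M\to S^3$ we attach a finite-dimensional cup product form, using a flat plane bundle over a surface in $S^3$. The equivariant signature of this form, divided by the degree of the map, is a function on $\Z_p$ which does not depend on the map. Computing it with two different maps gives a contradiction. The strategy comes from OpenAI's recent proof of the Hilbert--Smith conjecture, whose Witt groups of sheaves are replaced here by this one form. The argument works without change in every odd dimension, so it reproves the general case as well.

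MSC 2020 Primary: 57S10. Secondary: 57S05, 55N25, 55M05.
\end{abstract}

\section{Introduction}

An action of a topological group on a topological manifold is \emph{faithful} if only the identity element fixes every point. All actions in this paper are continuous. The following extension of Hilbert's Fifth Problem says which locally compact groups have such actions.

\begin{conjecture}[Hilbert--Smith]\label{hs}
Among locally compact groups, only Lie groups act faithfully on connected manifolds.
\end{conjecture}

For any given manifold, the structure theory of locally compact groups reduces Conjecture \ref{hs} to excluding the groups $\Z_p$ of $p$-adic integers (see Lee \cite{lee}). Dimensions one and two are treated by Montgomery--Zippin \cite{mz}. Yang \cite{yang} proved that the orbit space of a counterexample would have larger integral cohomological dimension than the manifold. Differentiable actions were excluded by Bochner--Montgomery \cite{bm}, Lipschitz actions by Repov\v s--\v S\v cepin \cite{rs}, and quasiconformal actions by Martin \cite{martin}.

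Pardon \cite{pardon} settled dimension three. He uses least area surfaces to show that certain incompressible surfaces form a lattice, finds one whose isotopy class is invariant, and concludes with Nielsen's classification of periodic mapping classes. A recent preprint of OpenAI \cite{openai} treats all dimensions. It develops Witt groups for a class of categories of sheaves with Verdier duality, and bounds denominators in these groups by localization and comparison with a semialgebraic theory.

Our purpose is to prove Pardon's theorem without either of these theories.

\begin{theorem}[Pardon \cite{pardon}]\label{main}
Let $p$ be a prime and $M$ a connected topological three-manifold. Then no action of $\Z_p$ on $M$ is faithful.
\end{theorem}

The proof uses only that three is odd. We therefore write it for dimension $n=2k+1$, and a reader interested in Theorem \ref{main} may put $k=1$ throughout. Allowing all $k$ gives the general statement.

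\begin{theorem}[OpenAI \cite{openai}]\label{general}
Theorem \ref{main} holds for connected topological manifolds of every finite dimension.
\end{theorem}

We use no result of \cite{pardon} or \cite{openai}. Besides textbook algebraic topology (chiefly Mayer--Vietoris and Poincar\'e duality), the inputs are Serre's finiteness theorem for the homotopy groups of odd spheres and the Riemann--Roch theorem for curves.

\subsection{Outline of the proof of Theorem \ref{main}}

Fix a closed surface $B\subseteq\R^3$ of genus two and a tubular neighborhood $T$ of it. There is a flat symplectic plane bundle $V$ over $B$ for which the cup product form on $H^1(B;V)$ has nonzero signature.\footnote{The cup product in degree one and the pairing on $V$ are both skew, so this form is symmetric. With constant coefficients there would be no signature to take.}

Let $\Z_p$ act on an oriented $M$, and let $f:M\to S^3=\R^3\cup\{\infty\}$ be an invariant map which tends to $\infty$ at infinity. The compact set $f^{-1}(B)$ may be wild, and we make no attempt to improve it. It still separates $f^{-1}(T)$, which is enough to define a symmetric form of finite rank on $H^1(f^{-1}(T);f^*V)$. The equivariant signature of this form is a locally constant function $\sigma_f:\Z_p\to\R$.

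Poincar\'e duality shows that $\sigma_f$ does not change under invariant homotopies of $f$. By Serre's theorem, the invariant homotopy class of $f$ is rationally determined by its degree. Hence $\sigma_f=(\deg f)\tau$ for a single function $\tau$. By the choice of $V$, this function is nonzero at the identity, and so on an open subgroup. We may take that subgroup to be all of $\Z_p$.

If a generator $g$ of $\Z_p$ moves some point, we can choose $f$ of positive degree supported on $p$ disjoint open sets which $g$ permutes cyclically. Then $\sigma_f(g)=0$, whereas $\tau(g)\neq0$.

\subsection{Sources of the ideas}

The overall strategy is that of \cite{openai}: test the action by invariant maps to an odd sphere, refine a signature by the characters of $\Z_p$, and use Serre's theorem to move a map onto a region which splits into sheets. In particular, the ideas of Section \ref{tools} and of Step 2 in Section \ref{proofsec} are taken from there. The idea of studying the intersection form of a substitute for an invariant surface is Pardon's \cite{pardon}.

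The signature of a codimension one cycle in an open manifold is due to Novikov \cite{novikov}. Twisting it by flat bundles over products of surfaces is the device Gromov \cite{gromov} used to reprove the topological invariance of rational Pontryagin classes. The equivariant signature of a form is from Atiyah--Singer \cite{as}.

What is added here is that the Novikov--Gromov signature has an equivariant version for actions of $\Z_p$ by homeomorphisms (Section \ref{sigsec}), and that it does the work of all the Witt theory in \cite{openai}. We also need neither Newman's theorem nor the reduction to a coordinate chart, which both earlier proofs use.

\section{Tools for compact orbit spaces}\label{tools}

This section records two standard facts about compact spaces. Neither assumes finite dimension or any local regularity, so both apply to orbit spaces.

From now on $n=2k+1\geq3$, and $G$ is a group isomorphic to $\Z_p$, written multiplicatively with identity $e$. Its nontrivial closed subgroups are the open subgroups $G_j\cong\Z_p$ of index $p^j$. Actions are not assumed faithful unless we say so. Manifolds are Hausdorff, second countable, and without boundary.\footnote{The last two conditions lose nothing. A faithful action restricts to one on the interior. To arrange second countability, choose for each $j$ a point moved by $G_j$, take a connected $\sigma$-compact open set $O$ containing these points and one entire orbit, and replace $M$ by $GO$.}

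Cohomology means sheaf cohomology \cite{bredon}. It agrees with \v Cech cohomology on all our spaces, and with singular cohomology on manifolds. We write $H_c^*$ for cohomology with compact supports, and $\int_N$ for integration of a top degree class in $H_c^*$ over an oriented manifold $N$.

\subsection{\v Cech cohomology}

\begin{lemma}\label{orbit}
Let $G$ act on a compact metrizable space $Y$.\\
\indent i.\ If $V$ is a local system pulled back from $Y/G$, then every class in $H^*(Y;V)$ is fixed by some $G_j$.\\
\indent ii.\ Pullback is an isomorphism $H^*(Y/G;\Q)\to H^*(Y;\Q)^G$.
\end{lemma}

\begin{proof}
We have $Y=\varprojlim Y/G_j$, so continuity of cohomology for compact spaces \cite[\S II.14]{bredon} gives:
\begin{equation}
H^*(Y;V)=\varinjlim H^*(Y/G_j;V).
\end{equation}
This proves (i). It also shows, by averaging over the finite groups $G/G_j$, that $H^*(Y;\Q)^G=\varinjlim H^*(Y/G_j;\Q)^{G/G_j}$. For a finite group action, the rational cohomology of the quotient is the invariant part of the rational cohomology \cite[\S II.19]{bredon}. Thus every term of the last limit is $H^*(Y/G;\Q)$, proving (ii).
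\end{proof}

\subsection{Maps to odd spheres}

Give $S^n=\R^n\cup\{\infty\}$ the base point $\infty$, and let $\iota\in H^n(S^n;\Q)$ be its orientation class.

\begin{lemma}\label{serre}
Let $X$ be a compact metrizable space with a base point.\\
\indent i.\ Every class in $H^n(X;\Q)$ has a positive multiple of the form $f^*\iota$, where $f:X\to S^n$ is a based map.\\
\indent ii.\ If based maps $f_0,f_1:X\to S^n$ satisfy $f_0^*\iota=f_1^*\iota$, then $\phi f_0$ and $\phi f_1$ are based homotopic for some based map $\phi:S^n\to S^n$ of positive degree.
\end{lemma}

\begin{proof}
Let $K$ be the mapping telescope of a sequence of based maps $S^n\to S^n\to\cdots$ of degrees $2,3,4,\ldots$. This is the rationalization of $S^n$, so $\pi_i(K)=\pi_i(S^n)\otimes\Q$ (see \cite{sullivan}). Since $n$ is odd, Serre's theorem \cite{serre} says that $\pi_i(S^n)$ is finite for $i\neq n$. Hence $K$ is a $K(\Q,n)$, and pulling back its fundamental class is a bijection from the free homotopy classes $[X,K]$ to the \v Cech group $H^n(X;\Q)$ \cite{huber}. The fundamental class restricts to $\iota/m!$ on the $m$th sphere.

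As $X$ is compact, any map or homotopy from $X$ to $K$ lies in a finite part of the telescope, which deformation retracts onto its last sphere. This gives both assertions apart from base points.

In (i), compose $f$ with a rotation to make it based. In (ii), the base point traces a loop in $S^n$ during the homotopy. Since $SO(n)$ is connected, this loop has the form $R_t(\infty)$ for a loop $R_t$ in $SO(n+1)$ based at the identity. Compose the homotopy with $R_t^{-1}$.
\end{proof}

\section{The equivariant signature of a cut}\label{sigsec}

In this section we attach a signature to an invariant compact set separating a manifold. The main point is Lemma \ref{excision}, which says that it can be computed in any invariant neighborhood of that set.

\subsection{Forms}

\begin{definition}\label{formdef}
A \emph{$G$-form} is a finite-dimensional real vector space $E$ with a symmetric bilinear form (possibly degenerate) and a linear action of $G$ which preserves the form and is trivial on some $G_j$. Diagonalizing the form with respect to an invariant inner product gives an invariant orthogonal splitting $E=E^+\oplus E^-\oplus E^0$ into a positive definite part, a negative definite part, and the radical. Define $\sign_E:G\to\R$ by:
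\begin{equation}
\sign_E(g)=\operatorname{tr}(g|E^+)-\operatorname{tr}(g|E^-).
\end{equation}
\end{definition}

The positive and negative parts of any other such splitting project isomorphically and equivariantly onto $E^+$ and $E^-$, so $\sign_E$ is well defined. It is locally constant, and $\sign_E(e)$ is the ordinary signature. It is additive over invariant orthogonal sums, and unchanged on dividing by an invariant subspace of the radical.

\begin{lemma}\label{linear}
Let $A$ be an invariant subspace of a $G$-form $E$. If $\langle x,x\rangle=0$ for every $x\in A^\perp$, then $\sign_A=\sign_E$.
\end{lemma}

\begin{proof}
After dividing by the radical of $E$, we may assume that $E$ is nondegenerate. By polarization the form vanishes on $J=A^\perp$. Hence $J\subseteq J^\perp=A$, and $J$ is the radical of $A$. Write $A=J\oplus A'$ with $A'$ invariant. Then $A'$ is nondegenerate, so $E=A'\oplus D$ with $D=(A')^\perp\supseteq J$, and $\dim D=\dim E-\dim A+\dim J=2\dim J$.

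Since $J\cap D^\pm=0$, both projections $J\to D^\pm$ are injective, and so bijective by the dimension count. Thus $D^+\cong D^-$ as representations, and $\sign_E=\sign_{A'}=\sign_A$.
\end{proof}

\subsection{Cuts}

We fix once and for all the following data, which exist by Lemma \ref{bundle} below:
\begin{enumerate}
\item A closed connected oriented $2k$-manifold $B$, and an identification of $T=B\times\R$ with an open subset of $\R^n$. We identify $B$ with $B\times\{0\}$.
\item A local system $V$ of finite-dimensional real vector spaces on $B$, with a nondegenerate $(-1)^k$-symmetric pairing $V\otimes V\to\R$, such that the form $\int_Bu\smile v$ on $H^k(B;V)$ has nonzero signature.
\end{enumerate}
Cup products of $V$-valued classes always use the pairing, so they have real coefficients and are symmetric in degree $k$. Pullbacks of $V$ are again denoted by $V$.

\begin{definition}
A \emph{cut} $(N,f)$ consists of an oriented $n$-manifold $N$, not necessarily connected, with an orientation-preserving action of $G$, and a $G$-invariant continuous map $f:N\to T$ such that $C=f^{-1}(B)$ is compact. Its \emph{sides} are $P=f^{-1}(B\times(-\infty,0])$ and $Q=f^{-1}(B\times[0,\infty))$.
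\end{definition}

The sides are closed, they cover $N$, and they meet in $C$. So there is an exact Mayer--Vietoris sequence, with coefficients in $V$ or in $\R$:
\begin{equation}\label{mv}
H_c^i(P)\oplus H_c^i(Q)\to H^i(C)\xrightarrow{\ \delta\ }H_c^{i+1}(N).
\end{equation}
As usual, $\delta(u\smile y|_C)=\delta u\smile y$ for $y\in H^*(N;V)$ \cite[\S II.7]{bredon}. Define a symmetric form on $H^k(C;V)$, and a subspace, by:
\begin{equation}
\langle u,v\rangle=\int_N\delta(u\smile v),\qquad
E(N)=\operatorname{im}\bigl(H^k(N;V)\to H^k(C;V)\bigr).
\end{equation}
Since $f\circ g=f$ for $g\in G$, the action lifts canonically to $f^*V$. It preserves the sides and the orientation, so $G$ acts on $H^k(C;V)$ preserving both the form and $E(N)$.

\begin{lemma}
$E(N)$ is a $G$-form.
\end{lemma}

\begin{proof}
A finite union of charts covering $C$ is a retract of an open subset of a Euclidean space \cite[\S IV.8]{dold}, and in that open subset $C$ lies in a compact polyhedron. So the inclusion $C\to N$ factors through a compact polyhedron, and $E(N)$ is finite-dimensional. By Lemma \ref{orbit}(i) applied to $C$, some $G_j$ fixes a basis of $E(N)$.
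\end{proof}

\begin{definition}
The \emph{signature} of a cut is the function $\sigma(N,f)=\sign_{E(N)}$ on $G$.
\end{definition}

\begin{lemma}\label{excision}
Let $(N,f)$ be a cut, and let $N'\subseteq N$ be an invariant open set containing $C$. Then $\sigma(N',f)=\sigma(N,f)$.
\end{lemma}

\begin{proof}
Both $\delta$ and integration commute with extension by zero from $N'$ to $N$. So the two cuts define the same form on $H^k(C;V)$, and $E(N)\subseteq E(N')$. We will use the following observation: if two classes in $H^k(C;V)$ extend over the same side, one of them with compact support, then they are orthogonal. Indeed, their product extends over that side with compact support, so it is killed by $\delta$.

Suppose first that $N'$ contains one of the sides, say $P$. Let $x\in E(N')$ be orthogonal to $E(N)$. Then:
\begin{equation}
\int_N\delta x\smile y=\langle x,y|_C\rangle=0\qquad\text{for all }y\in H^k(N;V).
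\end{equation}
By Poincar\'e duality, this integral identifies $H^k(N;V)$ with the dual of $H_c^{k+1}(N;V)$. Hence $\delta x=0$. By (\ref{mv}) we have $x=u+v$, where $u$ extends with compact support over $P$, and $v$ extends with compact support over $Q$. The class $x$ extends over $P$ because $P\subseteq N'$. The observation gives $\langle u,u\rangle=\langle u,x\rangle=\langle v,v\rangle=0$, and therefore:
\begin{equation}
\langle x,x\rangle=\langle x-u,x-u\rangle=\langle v,v\rangle=0.
\end{equation}
Lemma \ref{linear} now gives $\sigma(N',f)=\sigma(N,f)$.

In general, let $N''=N'\cup P$. This set is invariant, and it is open since it equals $N'\cup(N\setminus Q)$. It contains the side $P$ of $N$, while $N'$ contains the side $Q\cap N''$ of $N''$. Apply the first case twice.
\end{proof}

\begin{lemma}\label{homotopy}
Let $(N,f_0)$ be a cut, and let $F:N\times[0,1]\to T$ be a homotopy through invariant maps $f_t$ such that $F^{-1}(B)$ is compact. Then $\sigma(N,f_0)=\sigma(N,f_1)$.
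\end{lemma}

\begin{proof}
For each $t$, restriction identifies $H=H^k(N\times[0,1];F^*V)$ equivariantly with $H^k(N;f_t^*V)$. The cut $(N,f_t)$ thus gives a form $b_t$ on $H$, and $\sigma(N,f_t)$ is the signature of $H$ modulo the radical of $b_t$. It suffices to show that $b_t$ is independent of $t$.

The map $F$ has its own sequence (\ref{mv}). For $x,y\in H$, let:
\begin{equation}
c=\delta\bigl((x\smile y)|_{F^{-1}(B)}\bigr)\in H_c^n(N\times[0,1];\R).
\end{equation}
By naturality of $\delta$, we have $b_t(x,y)=\int_Nc|_{N\times\{t\}}$. This is independent of $t$, since the inclusions of the slices are properly homotopic.
\end{proof}

\begin{lemma}\label{sums}
Let $(N,f)$ be a cut, where $N$ is a disjoint union of open sets $N_0,\ldots,N_{d-1}$.\\
\indent i.\ If each $N_i$ is $G$-invariant, then $\sigma(N,f)=\sum_i\sigma(N_i,f)$.\\
\indent ii.\ If $d=p$ and $N_i=g^iN_0$, where $N_0$ is $G_1$-invariant and $g\in G\setminus G_1$, then $\sigma(N,f)$ vanishes at $g$.
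\end{lemma}

\begin{proof}
The space $E(N)$ is the orthogonal sum of the spaces $E(N_i)$, which gives (i). For (ii), choose a $G_1$-invariant splitting of $E(N_0)$ as in Definition \ref{formdef}, and carry it to $E(N_i)$ by $g^i$. Since $g^p\in G_1$, the sum of these is a $G$-invariant splitting of $E(N)$. Each of $E(N)^\pm$ is then a sum of $p$ subspaces which $g$ permutes cyclically, so $g$ has trace zero on both.
\end{proof}

\section{Actions of $\Z_p$ on connected manifolds are not faithful}\label{proofsec}

We now prove Theorems \ref{main} and \ref{general}. Let $G$ act on a connected manifold $M$.

\subsection{Step 1: Reduction to an oriented manifold of odd dimension}

If $\dim M$ is even or less than three, multiply $M$ by a Euclidean space with trivial action, so that its dimension becomes $n=2k+1\geq3$. The action lifts canonically to an orientation-preserving action on the orientation double cover. The subgroup of squares in $G$ is isomorphic to $\Z_p$ and preserves each component of that cover. If $G$ is faithful on $M$, then this subgroup is faithful on each component.

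We may therefore assume that $M$ is a connected oriented $n$-manifold and that $G$ preserves its orientation. Steps 2--4 apply to every such action, including the trivial one.

\subsection{Step 2: Invariant maps to the sphere}

Let $M^+=M\cup\{\infty\}$ be the one-point compactification, based at $\infty$ (an isolated point if $M$ is compact). The action extends to $M^+$. Since $M$ is connected, integration identifies $H^n(M^+;\Q)=H^n_c(M;\Q)$ with $\Q$.

\begin{definition}
A \emph{test map} is a based $G$-invariant continuous map $f:M^+\to S^n$ whose degree, the integer $\deg f=\int_Mf^*\iota$, is positive. We write $f_0\simeq f_1$ if $f_0$ and $f_1$ are homotopic through test maps.
\end{definition}

\begin{lemma}\label{existence}
For every nonempty invariant open set $U\subseteq M$, there is a test map $f$ with $f^{-1}(\R^n)\subseteq U$.
\end{lemma}

\begin{proof}
Take a class of integral one in $H^n_c(U;\Q)=H^n(U^+;\Q)$. Its orbit is finite by Lemma \ref{orbit}(i). The sum of the orbit is invariant and has positive integral, and by Lemma \ref{orbit}(ii) it comes from $U^+/G$. Lemma \ref{serre}(i) realizes a positive multiple of it by a based map $U^+/G\to S^n$. Let $f$ be the composite $M^+\to U^+\to U^+/G\to S^n$, where the first map collapses the complement of $U$.
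\end{proof}

\begin{lemma}\label{uniqueness}
If $f_0,f_1$ are test maps of the same degree, then $\phi f_0\simeq\phi f_1$ for some based map $\phi:S^n\to S^n$ of positive degree.
\end{lemma}

\begin{proof}
By Lemma \ref{orbit}(ii), the induced maps $M^+/G\to S^n$ pull $\iota$ back to the same class. Apply Lemma \ref{serre}(ii) to $X=M^+/G$.
\end{proof}

\subsection{Step 3: The signature of a test map}

If $f$ is a test map, then $f^{-1}(T)$ is an invariant open subset of $M$, and $f^{-1}(B)$ is compact. So we may define:
\begin{equation}
\sigma_f=\sigma(f^{-1}(T),f).
\end{equation}

\begin{lemma}\label{invariance}
If $f_0\simeq f_1$, then $\sigma_{f_0}=\sigma_{f_1}$.
\end{lemma}

\begin{proof}
Choose $\epsilon>0$ so that $T$ contains the $\epsilon$-neighborhood of $B$ in $S^n$. Since $M^+$ is compact, we may subdivide the homotopy $F=(f_t)$ and assume that each path $t\mapsto f_t(x)$ has diameter less than $\epsilon$. The set:
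\begin{equation}
N=\{x\in M\mid f_t(x)\in T\text{ for all }t\in[0,1]\}
\end{equation}
is open and invariant, and $N\times[0,1]$ contains the compact set $F^{-1}(B)$. By Lemmas \ref{excision} and \ref{homotopy}, $\sigma_{f_0}=\sigma(N,f_0)=\sigma(N,f_1)=\sigma_{f_1}$.
\end{proof}

\begin{lemma}\label{multiple}
If $f$ is a test map and $\phi:S^n\to S^n$ is a based map of degree $d>0$, then $\sigma_{\phi f}=d\,\sigma_f$.
\end{lemma}

\begin{proof}
Choose disjoint open balls $D_1,\ldots,D_d\subseteq\R^n$. Let $\phi_i:S^n\to S^n$ map $D_i$ onto $\R^n$ by an orientation-preserving homeomorphism and send everything else to $\infty$. Based self-maps of $S^n$ are classified up to based homotopy by degree. So by Lemma \ref{invariance} we have $\sigma_{\phi_if}=\sigma_f$, and we may assume that $\phi$ equals $\phi_i$ on $D_i$ and is $\infty$ outside the balls. The cut defined by $\phi f$ is then the disjoint union of the cuts defined by the maps $\phi_if$, and Lemma \ref{sums}(i) applies.
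\end{proof}

\subsection{Step 4: The signature is proportional to the degree}

\begin{lemma}\label{proportional}
The function $\sigma_f/\deg f$ on $G$ is the same for all test maps $f$, and it is nonzero at $e$.
\end{lemma}

\begin{proof}
By Lemma \ref{multiple}, the ratio is unchanged when $f$ is composed with a based self-map of $S^n$ of positive degree. Such compositions make the degrees of any two test maps equal, and by Lemma \ref{uniqueness} a further one makes them homotopic. The first assertion follows from Lemma \ref{invariance}.

The number $\sigma_f(e)$ is an ordinary signature, whose definition does not involve the action. For the second assertion we may therefore replace the action by the trivial one, and then, by the first assertion, use any test map we like. Take one which sends an oriented chart homeomorphically onto $\R^n$ and its complement to $\infty$. Its cut is $(T,\operatorname{id})$, for which $C=B$ and $E(T)=H^k(B;V)$, with the form $\pm\int_Bu\smile v$. This has nonzero signature by the choice of $V$.
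\end{proof}

\subsection{Step 5: The contradiction}

Suppose now that the action is faithful. Choose a test map $f$ by Lemma \ref{existence}. The function $\sigma_f$ is locally constant and nonzero at $e$, so it is nowhere zero on some $G_j$. Replace $G$ by $G_j$. The action is still faithful, $f$ is still a test map, and now $\sigma_f$ vanishes nowhere.

Let $g\in G\setminus G_1$, and choose $x\in M$ with $gx\neq x$. The stabilizer of $x$ is a proper closed subgroup, so it lies in $G_1$. Hence the image of $x$ in the Hausdorff space $M/G_1$ has $p$ distinct translates under $G/G_1$, and so has an open neighborhood with $p$ disjoint translates. The preimage $W\subseteq M$ of this neighborhood is $G_1$-invariant, and:
\begin{equation}
U=W\sqcup gW\sqcup\cdots\sqcup g^{p-1}W
\end{equation}
is a nonempty $G$-invariant open set.

By Lemma \ref{existence}, there is a test map $h$ with $h^{-1}(T)\subseteq U$. Lemma \ref{sums}(ii), with $N_0=h^{-1}(T)\cap W$, gives $\sigma_h(g)=0$. But Lemma \ref{proportional} gives:
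\begin{equation}
\sigma_h(g)=\frac{\deg h}{\deg f}\,\sigma_f(g)\neq0.
\end{equation}
So the action cannot be faithful, and Theorems \ref{main} and \ref{general} follow.\qed

\section{A flat bundle over a closed surface}

It remains to supply the data fixed in Section \ref{sigsec}. No action of $\Z_p$ is involved here.

\begin{lemma}\label{bundle}
For each $k\geq1$, there exist a closed connected oriented $2k$-manifold $B$ and a real local system $V$ of finite rank on $B$, with a nondegenerate $(-1)^k$-symmetric pairing, such that $B\times\R$ is homeomorphic to an open subset of $\R^{2k+1}$ and the cup product form on $H^k(B;V)$ has nonzero signature.
\end{lemma}

Flat bundles of nonzero signature go back to Atiyah \cite{atiyah}, Lusztig \cite{lusztig}, and Meyer \cite{meyer}. We include a direct computation, which is the Eichler--Shimura isomorphism in weight three \cite[Chapter 8]{shimura}.

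\begin{proof}
First let $k=1$. Take a closed oriented hyperbolic surface $\Sigma$ of genus two. An embedding of $\Sigma$ in $\R^3$ has a tubular neighborhood $\Sigma\times\R$. The holonomy of $\Sigma$ has even Euler number, so it lifts to $SL_2(\R)$. Thus $\Sigma$ is the quotient of the upper half plane by a torsion-free discrete subgroup $\Gamma\subseteq SL_2(\R)$. Let $V$ be the local system given by the standard action of $\Gamma$ on $\R^2$, with the determinant pairing.

A hyperbolic matrix fixes no nonzero vector, so $H^0(\Sigma;V)=0$. By duality $H^2(\Sigma;V)=0$. Hence $\dim H^1(\Sigma;V)=-2\chi(\Sigma)=4$.

Let $S$ be the space of holomorphic functions $\varphi$ on the upper half plane such that $\varphi(\gamma z)=(cz+d)^3\varphi(z)$ for all $\gamma=\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\Gamma$. These are the sections of a line bundle on $\Sigma$ whose square is the cube of the canonical bundle. It has degree three, so $\dim_{\mathbb C}S=2$ by Riemann--Roch. For $\varphi\in S$, put:
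\begin{equation}
\omega_\varphi=\operatorname{Re}\left(\varphi(z)\begin{pmatrix}z\\1\end{pmatrix}dz\right).
\end{equation}
Since $\binom{\gamma z}{1}=(cz+d)^{-1}\gamma\binom z1$ and $\gamma^*dz=(cz+d)^{-2}dz$, this descends to a closed $V$-valued one-form on $\Sigma$. Writing $z=x+iy$ and pairing coefficients by the determinant, we find:
\begin{equation}
\omega_\varphi\wedge\omega_\varphi=\tfrac12|\varphi|^2(z-\bar z)\,dz\wedge d\bar z=2y|\varphi|^2\,dx\wedge dy.
\end{equation}
So the real-linear map $\varphi\mapsto[\omega_\varphi]$ from $S$ to $H^1(\Sigma;V)$ is injective with positive definite image. Both spaces have real dimension four, so the signature is four. This is all that Theorem \ref{main} requires.

For general $k$, take $B=\Sigma^k$ with the $k$-fold external tensor power of this local system. By the K\"unneth formula its $k$th cohomology is $H^1(\Sigma;V)^{\otimes k}$. Up to an overall sign, the form is the tensor power of the one above, so it is definite. Finally, by induction there are open embeddings:
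\begin{equation}
\Sigma^{k-1}\times(\Sigma\times\R)\hookrightarrow\Sigma^{k-1}\times\R^3=(\Sigma^{k-1}\times\R)\times\R^2\hookrightarrow\R^{2k+1}.
\end{equation}
Their composite is the required embedding of $B\times\R$.
\end{proof}

\end{document}
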